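\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{defi}{Definition}

\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wD}{w\mathfrak{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
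\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dto}{\dashrightarrow}

\title[Asymptotic Dimension of Birational Groups]{Asymptotic Dimension and Decomposition Complexity of Groups of Birational Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guentner, Tessera and Yu proved that countable linear groups have finite decomposition complexity. We study the coarse geometry of the larger class of countable groups that act faithfully by birational transformations on a variety, of any dimension, in characteristic zero. We show that such a group has finite asymptotic dimension whenever its virtual cohomological dimension is finite, and that it always has weak finite decomposition complexity. Examples include the countable subgroups of all Cremona groups and polynomial automorphism groups in characteristic zero. The Stable Borel Conjecture follows for closed aspherical manifolds whose fundamental group is in this class.
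\end{abstract}

\maketitle

\section{Introduction}

Yu's proof of the Novikov Conjecture for groups with finite asymptotic dimension and a finite classifying space \cite{Yu} raised the problem of deciding which groups have finite asymptotic dimension. Some linear groups do not. Nevertheless, Guentner, Higson and Weinberger showed that all countable linear groups are exact \cite{GHW}, and Guentner, Tessera and Yu showed that they have \emph{finite decomposition complexity} \cite{GTY12}. Both proofs use actions on symmetric spaces and buildings. We consider the following class of groups, for which no such actions are available.

\begin{defi}
A \emph{birational group} is a countable group that embeds in the group $\Bir(X)$ of birational transformations of a geometrically irreducible variety $X$ over a field of characteristic zero.
\end{defi}

This class contains the countable subgroups of $GL_n(\C)$, of the polynomial automorphism group of $\C^n$, and of the Cremona group $\Bir(\mathbb{P}^n_\C)$. Determining which properties of linear groups extend to it is a guiding problem in the subject. For surfaces one can use Cantat's action on an infinite dimensional hyperbolic space \cite{Can}. In higher dimensions, the $p$-adic method of Cantat and Xie \cite{CX}, and the commensurating and cubical actions of Cantat--Cornulier \cite{CC} and Lonjou--Urech \cite{LU}, constrain groups with strong rigidity properties. To our knowledge, the asymptotic dimension of general birational groups has not been treated in the literature. Our main result is the following.

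\begin{thm}[Theorem~\ref{thm:asdim}]
If $G$ is a birational group of finite virtual cohomological dimension, then $\asdim(G)\leq \vcd(G)+1$.
\end{thm}

Here, and throughout, countable groups carry proper left invariant metrics. Some hypothesis on $G$ is needed, since $\Z\wr\Z\subset PGL_2(\C)$ has infinite asymptotic dimension. We deduce the theorem from a statement about all birational groups.

\begin{thm}[Theorem~\ref{thm:wFDC}]
Every birational group has weak finite decomposition complexity.
\end{thm}

Weak finite decomposition complexity implies exactness \cite[Theorem 4.3]{GTY13}. Finite asymptotic dimension has further consequences for assembly maps, among them the following.

\begin{cor}[Corollary~\ref{cor:borel}]
A closed aspherical manifold whose fundamental group is birational satisfies the Stable Borel Conjecture.
\end{cor}

The proof of Theorem~\ref{thm:wFDC} is an induction on $\dim X$, with two decompositions at each step. The first cuts $G$ into \emph{slabs}, on which all the degrees of a birational map are constant up to a bounded factor. Degrees grow subexponentially along paths in a slab. This lets us attach a slowly varying polarization of $X$ to the points of a slab (Section~\ref{sec:slabs}).

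The second decomposition comes from a Margulis lemma for polarizations (Theorem~\ref{thm:margulis}). To each polarization it attaches boundedly many fibrations or projective models, one of which is unchanged by small perturbations. Related dichotomies for surface maps of slow degree growth appear in \cite{DF, BC}. Our version rests on Birkar's theorems on Fano type fibrations \cite{Bir23, Bir24}. The induction in Section~\ref{sec:models} follows the pattern of his proof of boundedness, up to isomorphism in codimension one, for rationally connected Calabi--Yau pairs \cite{Bir23}. The difference is that our log canonical classes are small rather than trivial.

To pass to asymptotic dimension, we show in Section~\ref{sec:cd} that a group of cohomological dimension $d$ with weak finite decomposition complexity has asymptotic dimension at most $d+1$. This uses obstruction theory with bounded cochains, an approach due to Dranishnikov \cite{Dra}.

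\section{Decomposition Complexity and Cohomological Dimension}\label{sec:cd}

This section contains the coarse geometry that we need. After fixing terminology, we prove a dimension reduction for subsets of a group of finite cohomological dimension (Proposition~\ref{prop:reduce}) and apply it to decomposition complexity.

\begin{definition}[\cite{GTY13}]
A \emph{metric family} is a set of metric spaces. A family $\cX$ is \emph{$(R,m)$-decomposable} over a family $\cY$ if each member of $\cX$ is a union of $m+1$ subspaces, each of which is an $R$-disjoint union of members of $\cY$. It is \emph{$m$-decomposable} over a collection of families if, for each $R$, it is $(R,m)$-decomposable over some family in the collection.

We write $\asdim(\cX)\leq m$ if $\cX$ is $m$-decomposable over the uniformly bounded families. Let $\wD$ be the smallest collection that contains the uniformly bounded families and contains every family that is $m$-decomposable over it for some $m$. Its elements have \emph{weak finite decomposition complexity}.
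\end{definition}

Simplicial complexes are given the $\ell^1$-metric. We use four known facts.
\begin{enumerate}
\item[(D1)] $\wD$ is closed under passing to coarsely embedded families, combining finitely many families, and forming unions of a bounded number of members \cite[\S3]{GTY13}.
\item[(D2)] The countable groups in $\wD$ include the linear groups and the abelian groups, and are closed under subgroups and extensions \cite{GTY12, GTY13}.
\item[(D3)] $\asdim(\cX)\leq N$ if and only if, for each $\varepsilon>0$, the members of $\cX$ admit $\varepsilon$-Lipschitz maps to complexes of dimension at most $N$ with uniformly bounded preimages of open stars. The complexes can be taken to be nerves of covers. (See \cite{BD}; the proof is uniform in families.)
\item[(D4)] If $\cX$ is $m$-decomposable over the families of asymptotic dimension at most $k$, then $\asdim(\cX)\leq m+k$ \cite[Theorem 2.19]{NR}.
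\end{enumerate}

\begin{proposition}\label{prop:reduce}
Let $G$ be a countable group with $\cd(G)\leq d$, where $d\geq1$, and let $\cY$ be a family of subsets of $G$. If $N\geq d+2$ and $\asdim(\cY)\leq N$, then $\asdim(\cY)\leq N-1$.
\end{proposition}

\begin{proof}
The standard resolution $\Z[G^{k+1}]$ is homotopy equivalent to a projective resolution of length $d$. So there are equivariant maps $h\colon \Z[G^{k+1}]\to\Z[G^{k+2}]$ with
\begin{equation}\label{eq:homotopy}
\partial h+h\partial=\mathrm{id}\quad\text{in degrees } k\geq d+1 .
\end{equation}

Fix $\varepsilon>0$. For $Y\in\cY$, let $f\colon Y\to K$ be an $\varepsilon$-Lipschitz map to a nerve, as in (D3). Order the vertices of $K$ and choose a point of $Y$ in the preimage of each open star. Each simplex of $K$ then determines a tuple in $G$, denoted by the same letter. These tuples have diameter at most some $R$ that is independent of $Y$.

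By equivariance and properness there is a $T$ with the following property: if $\sigma$ has at most $N+1$ entries and diameter at most $R$, then all tuples obtained from $\sigma$ by taking faces and applying $h$ at most twice lie in the $T$-neighborhood of $\sigma$. Every computation below concerning a simplex $\sigma$ of $K$ takes place in this neighborhood.

The $T$-neighborhoods of the members of $\cY$ also have asymptotic dimension at most $N$. Given $\theta>0$, we can therefore cover the $T$-neighborhood of $Y$ by a collection $\cU$, bounded independently of $Y$, such that:
\begin{itemize}
\item for each simplex $\sigma$ of $K$, the set $\cU_\sigma$ of members meeting the $T$-neighborhood of $\sigma$ has at most $N+1$ elements;
\item there is a partition of unity $\varphi$ subordinate to $\cU$ that is $\theta$-Lipschitz as a map to $\R[\cU]$ with the $\ell^1$-norm.
\end{itemize}
For each point $y$, let $\ell(y)\in\Z[\cU]$ be the basis vector of some member containing $y$.

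Define cochains with values in $\Lambda^{N+1}\R[\cU]$ by
\begin{align*}
c(y_0,\dots,y_N)&=\ell(y_0)\wedge\dots\wedge\ell(y_N),\\
c'(y_0,\dots,y_N)&=\varphi(y_0)\wedge\dots\wedge\varphi(y_N),\\
w(y_0,\dots,y_{N-1})&=\sum_i(-1)^i\varphi(y_0)\wedge\dots\wedge\varphi(y_i)\wedge\ell(y_i)\wedge\dots\wedge\ell(y_{N-1}).
\end{align*}
Near $\sigma$ all these vectors have coordinate sum $1$ and lie in $\R[\cU_\sigma]$, so any $N+2$ of them have zero exterior product. Hence $c$ and $c'$ are cocycles there, and the prism formula gives $\delta w=c-c'$. In the maximum norm for the standard basis, $|w|\leq N$ and $|c'(y_0,\dots,y_N)|\leq\theta\, d(y_0,y_1)$. Choose $\theta$, depending only on $R$, so that $|c'h|\leq1$ on the $(N-1)$-simplices of $K$.

By \eqref{eq:homotopy}, $\delta(ch)=c$ and $\delta(c'h)=c'$. Thus $a=ch-w-c'h$ is a cocycle of degree $N-1\geq d+1$, and $a=\delta(ah)$. Taking integer and fractional parts coordinatewise, put
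\[
b=ch-\delta\lfloor ah\rfloor=w+c'h+\delta\{ah\}.
\]
The first expression shows that $b$ is integral and $\delta b=c$. The second shows that $|b|\leq 2N+1$ on $K$. Moreover, $b(\tau)\in\Lambda^{N+1}\Z[\cU_\tau]$ for each $(N-1)$-simplex $\tau$.

Let $S_\sigma$ be the $(N-1)$-skeleton of the simplex spanned by $\cU_\sigma$. It is a simplex or an $(N-1)$-sphere, and in either case $\pi_{N-1}(S_\sigma)=\Lambda^{N+1}\Z[\cU_\sigma]$. We construct a map $g$ on $K$ with $g(\sigma)\subset S_\sigma$. On the $(N-1)$-skeleton, start with the simplicial map given by $\ell$ and alter it on each $(N-1)$-simplex $\tau$, relative to $\partial\tau$, by $-b(\tau)$. On the boundary of an $N$-simplex $\sigma$ the new map represents $c(\sigma)-\delta b(\sigma)=0$, so it extends over $\sigma$.

Because $b$ is bounded, these alteration and extension problems fall into finitely many isomorphism types, depending only on $N$. Fix a piecewise linear solution of each. Then $g$ is $L$-Lipschitz on each simplex, with $L=L(N)$. Two points $x,y\in K$ at distance less than $2$ are both within $\|x-y\|_1$ of a point in a common face, namely their normalized coordinatewise minimum. Assuming $L\geq1$, it follows that $g$ is $2L$-Lipschitz.

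So $g\circ f$ is a $2L\varepsilon$-Lipschitz map to a complex of dimension at most $N-1$. The preimage of the star of $U\in\cU$ lies within $R+T$ of $U$. Since $\varepsilon$ was arbitrary, (D3) applies.
\end{proof}

\begin{theorem}\label{thm:cd}
If a countable group $G$ belongs to $\wD$ and $\vcd(G)<\infty$, then $\asdim(G)\leq\vcd(G)+1$.
\end{theorem}

\begin{proof}
We may assume that $G$ is infinite and, after passing to a finite index subgroup, that $\cd(G)=d<\infty$. Call a metric family $\cX$ \emph{good} if every family of subsets of $G$ that are isometric to members of $\cX$ has asymptotic dimension at most $d+1$. Uniformly bounded families are good.

Suppose that $\cX$ is $m$-decomposable over the good families, and let $\cY$ be a family of subsets of $G$ isometric to members of $\cX$. By (D4), $\asdim(\cY)\leq m+d+1$. Repeated use of Proposition~\ref{prop:reduce} gives $\asdim(\cY)\leq d+1$, so $\cX$ is good. Hence every family in $\wD$ is good, including $\{G\}$.
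\end{proof}

\section{Decomposition of a Birational Group Into Slabs}\label{sec:slabs}

In this section, $X$ is a smooth complex projective variety of dimension $n\geq2$. We define the slabs of a subgroup of $\Bir(X)$ and construct slowly varying polarizations on them (Proposition~\ref{prop:slow}).

A \emph{model} of $X$ is a normal projective variety with a birational map to $X$. The direct limit, under pullback, of the real N\'eron--Severi spaces of the smooth models carries an intersection product, and $\Bir(X)$ acts on it preserving this product. Write $a\leq b$ if $b-a$ is pseudo-effective. A \emph{polarization} is a nef and big class in the limit. The set $\Pol(X)$ of polarizations has the invariant metric
\[
\rho(a,b)=\inf\{t\geq 0 \mid e^{-t}a\leq b\leq e^{t}a\}.
\]

Intersection products of nef classes are monotone for $\leq$. We also use the following inequalities for polarizations; see \cite[\S1.6 and Theorem 2.2.15]{Laz} and \cite[Theorem F]{BFJ}.
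\begin{enumerate}
\item[(N1)] (Hodge) The form $(u,v)\mapsto u\cdot v\cdot a_3\cdots a_n$ has at most one positive eigenvalue.
\item[(N2)] (Khovanskii--Teissier) $(a_1\cdots a_m\cdot h^{n-m})^m\geq\prod_i (a_i^m\cdot h^{n-m})$.
\item[(N3)] (Siu) $a\leq n\,\dfrac{a\cdot b^{n-1}}{b^n}\,b$. Here $a$ need only be nef.
\item[(N4)] (Diskant) If $a^n=1$, $u=a^{n-1}\cdot b$, $v=b^n$, and $s$ is maximal with $sb\leq a$, then
\[
u^{n/(n-1)}-v^{1/(n-1)}\geq\big(u^{1/(n-1)}-s\,v^{1/(n-1)}\big)^n .
\]
\end{enumerate}

We begin with Ptolemy's inequality in Lorentzian signature.

\begin{lemma}\label{lem:ptolemy}
Let $q$ be a form as in {\rm (N1)}, and let $u,v,w,h$ be nef. Then
\[
\sqrt{q(u,w)q(v,h)}\leq\sqrt{q(u,v)q(w,h)}+\sqrt{q(v,w)q(u,h)} .
\]
\end{lemma}

\begin{proof}
Call the three square roots $\alpha,\beta,\gamma$. The Gram matrix of $u,v,w,h$ has at most one positive eigenvalue. This remains true when its non-negative diagonal is replaced by zero. The new matrix has trace zero, so its determinant is at most zero. That determinant is
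\[
-(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma),
\]
which would be positive if $\alpha>\beta+\gamma$.
\end{proof}

\begin{lemma}\label{lem:growth}
For each $c\geq1$ there is a constant $C=C(n,c)$ with the following property. Let $h,a_0,\dots,a_r$ be polarizations such that $\rho(a_i,a_{i+1})\leq\log c$ and $a_i^j\cdot h^{n-j}\leq c\,a_{i'}^j\cdot h^{n-j}$ for all $i,i',j$. Then
\[
a_r\leq\exp\big(C\log^n(r+2)\big)\,a_0 .
\]
\end{lemma}

\begin{proof}
Put $d_j=\min_i a_i^j\cdot h^{n-j}$. By (N2), every ratio $(a_{i_1}\cdots a_{i_m}\cdot h^{n-m})/d_m$ is at least $1$. Let $F_m(l)$ be the largest such ratio whose indices lie in an integer interval of length $2^l$. Then $F_1(l)\leq c$ and $F_m(0)\leq c^{m+1}$.

Let $m\geq2$ and $l\geq1$, and consider indices in an interval of length $2^l$ with midpoint $p$. Suppose that two of them satisfy $i_1<p<i_2$. Put $q(u,v)=u\cdot v\cdot a_{i_3}\cdots a_{i_m}\cdot h^{n-m}$. For $i\in\{i_1,p,i_2\}$ we have $d_{m-1}\leq q(a_i,h)\leq F_{m-1}(l)\,d_{m-1}$. Lemma~\ref{lem:ptolemy} therefore gives
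\[
q(a_{i_1},a_{i_2})\leq4F_{m-1}(l)\max\{q(a_{i_1},a_p),\,q(a_p,a_{i_2})\}.
\]
That is, one of the two indices can be replaced by $p$ at the cost of a factor $4F_{m-1}(l)$. After fewer than $m$ replacements, all indices lie in one half of the interval. Hence
\[
F_m(l)\leq\big(4F_{m-1}(l)\big)^mF_m(l-1).
\]
By induction on $m$, $\log F_m(l)=O\big((l+1)^{m-1}\big)$, with constants depending only on $n$ and $c$. Finally, (N3) gives $a_r\leq nF_n(l)\,a_0$ when $2^l\geq r$.
\end{proof}

Fix a countable subgroup $G$ of $\Bir(X)$ and an ample class $H$ on $X$.

\begin{definition}
A subset $\Sigma\subset G$ is a \emph{$c$-slab} if $(xH)^j\cdot H^{n-j}\leq c\,(yH)^j\cdot H^{n-j}$ for all $x,y\in\Sigma$ and $0\leq j\leq n$. The metric family of all $c$-slabs is denoted by $\cS_c$.
\end{definition}

\begin{lemma}\label{lem:slabs}
The group $G$ is $(n+1)$-decomposable over $\{\cS_c\mid c\geq1\}$.
\end{lemma}

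\begin{proof}
Define $\psi\colon G\to\R^{n+1}$ by $\psi(x)=\big(\log((xH)^j\cdot H^{n-j})\big)_j$. Then $\|\psi(x)-\psi(xs)\|_\infty\leq n\rho(H,sH)$. Balls in $G$ are finite, so for each $R$ there is an $R'$ such that $\psi$ takes $R$-close points to $R'$-close points. Pull back a uniformly bounded cover of $\R^{n+1}$ by $n+2$ collections that are $(R'+1)$-disjoint.
\end{proof}

\begin{proposition}\label{prop:slow}
Given $c\geq1$ and $R,\delta>0$, there is a finite set $P\subset\Pol(X)$ with the following property. For each $c$-slab $\Sigma$ there are polarizations $z_x\in xP$, for $x\in\Sigma$, such that $\rho(z_x,z_y)\leq\delta$ whenever $d(x,y)\leq R$.
\end{proposition}

\begin{proof}
A \emph{path} will mean a sequence $x_0,\dots,x_r$ in $\Sigma$ with $d(x_i,x_{i+1})\leq R$. The distances $\rho(x_iH,x_{i+1}H)$ are bounded in terms of $R$. Let $\theta>0$. By Lemma~\ref{lem:growth}, there is an $r_0$, independent of $\Sigma$, such that
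\begin{equation}\label{eq:subexp}
e^{-\theta r}x_rH\leq x_0H\quad\text{for every path with }r>r_0.
\end{equation}

Let $\cK_x$ be the convex hull of the classes $e^{-\theta r}x_rH$, taken over the paths with $x_0=x$ and $0\leq r\leq r_0$. As $\Sigma$ and $x$ vary, only finitely many polytopes $x^{-1}\cK_x$ occur. In each of them choose a class $z$ maximizing $z^n$. Let $P$ be the set of chosen classes, and let $z_x\in\cK_x$ be the corresponding translate. Differentiating along segments gives $z_x^{n-1}\cdot u\leq z_x^n$ for all $u\in\cK_x$.

Suppose that $d(x,y)\leq R$. Placing $x$ in front of a path from $y$ and using \eqref{eq:subexp}, we see that each element of $\cK_y$ is at most $e^\theta u$ for some $u\in\cK_x$. The same holds with $x$ and $y$ exchanged. Hence
\[
z_x^{n-1}\cdot z_y\leq e^\theta z_x^n\qquad\text{and}\qquad z_y^n\geq e^{-n\theta}z_x^n .
\]
Rescale both classes by the same factor so that $z_x^n=1$, and apply (N4) with $a=z_x$ and $b=z_y$. By (N2), $e^{-n\theta}\leq v\leq u^n\leq e^{n\theta}$. Therefore $s\geq e^{-\delta}$ if $\theta$ is small enough in terms of $n$ and $\delta$. By symmetry, $\rho(z_x,z_y)\leq\delta$.
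\end{proof}

\section{Curves of Small Degree and Bounded Models}\label{sec:models}

This section is devoted to birational geometry over $\C$. Its goal is Proposition~\ref{prop:divisors}, which controls the divisors met by curves on which an adjoint class is small.

We follow the terminology of \cite{KM, BCHM}, except that $a(F,Y,B)$ denotes the \emph{log} discrepancy. A pair is \emph{$\varepsilon$-lc} if all its log discrepancies are at least $\varepsilon$. Prime divisors on different models are identified when they define the same valuation, and $\Div(Y)$ is the set of those lying on $Y$. A \emph{fibration} is a dominant rational map with irreducible general fiber; birational maps are allowed. For a fibration $Y\dto Z$, the restriction of a valuation $\ord_F$ to $\C(Z)$ is either trivial or equal to $m_F\ord_D$, for a divisor $D$ over $Z$ and an integer $m_F\geq1$. Accordingly, we say that $F$ is \emph{horizontal} or that it \emph{lies over} $D$.

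\begin{definition}
A \emph{covering family} $C$ on $X$ is a smooth projective family of connected curves over a smooth variety, with a dominant rational map from its total space to $X$ that is non-constant on the general member. For a class $D$ on a model of $X$, we write $D\cdot C$ for its degree on the general member.
\begin{enumerate}
\item A smooth model is \emph{adapted} to $C$ if each closed subset of codimension at least two is missed by the general member.
\item The family $C$ is \emph{negative} if $K_Z\cdot C<0$ for every fibration $X\dto Z$, with $Z$ smooth and projective, that does not contract the general member.
\item A set of covering families is \emph{connecting} if the only rational functions that are constant on the general member of each family are the constants.
\end{enumerate}
\end{definition}

Adapted models exist. Indeed, by generic flatness only finitely many prime divisors of the total space map into codimension two in $X$. Each of them restricts to a divisorial valuation of $\C(X)$, and it suffices to extract these valuations. A smooth model dominating an adapted one is adapted, and the new exceptional divisors have degree zero. So $K\cdot C$, and $E\cdot C$ for a divisor $E$ over $X$, do not depend on the adapted model used to compute them.

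Pseudo-effective classes have non-negative degree on $C$. The image of a negative family under a fibration that does not contract it is negative. For a set $\cC$ of covering families, put
\[
I(\cC)=\{E\mid E\cdot C>0\text{ for some }C\in\cC\}.
\]

An \emph{$(n,r,\varepsilon)$-Fano type fibration} consists of a projective $\varepsilon$-lc pair $(Y,B)$ of dimension $n$, a contraction $f\colon Y\to Z$, and a very ample divisor $A$ on $Z$, such that $-K_Y$ is big over $Z$, $A^{\dim Z}\leq r$, and $K_Y+B\sim_\R f^*L$ with $A-L$ ample. The map $f$ may be constant or birational.

\begin{theorem}[{Birkar, \cite[Theorems 1.2--1.4]{Bir24} and \cite[Theorem 1.1]{Bir23}}]\label{thm:birkar}
Fix $n$, $r$ and $\varepsilon>0$.
\begin{enumerate}
\item[(i)] The total spaces $Y$ of $(n,r,\varepsilon)$-Fano type fibrations form a bounded family. So do the pairs $(Y,D)$ with $D$ reduced and $\frac12D\leq B$.
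\item[(ii)] There is a $t>0$ such that, for each such fibration, $(Y,B+tP)$ is klt whenever $P\geq0$ is $\Q$-Cartier and $f^*A+B-P$ is pseudo-effective.
\item[(iii)] There is a rational $\delta_0=\delta_0(n,\varepsilon)\in(0,1]$ with the following property. Let $(Y,B)$ be an $\varepsilon$-lc pair of dimension $n$, with $B$ rational, and let $Y\to Z$ be a contraction of quasi-projective varieties. If $K_Y+B\sim_\Q0$ over $Z$ and $-K_Y$ is big over $Z$, then $a(F,Y,B)\geq\delta_0m_F$ for every $F$ that is not horizontal. \qed
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:ample}
If $Y$ is the $\Q$-factorial total space of an $(n,r,\varepsilon)$-Fano type fibration, then there is a very ample $A_Y$ such that $A_Y-f^*A$ and $A_Y\pm K_Y$ are ample and $A_Y^n$ is bounded in terms of $n,r,\varepsilon$.
\end{lemma}

\begin{proof}
Add half the pullback of a general member of $|A|$ to $B$, and replace $A$ by $2A$. Theorem~\ref{thm:birkar}(i), applied to this fibration, gives a very ample $H_0$ with $H_0^n$ and $H_0^{n-1}\cdot f^*A$ bounded. Then $H_1=H_0+f^*A$ is very ample, and $H_1^n$ is bounded by (N3).

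Return to the original $B$. By Theorem~\ref{thm:birkar}(ii), $(Y,(1+t)B)$ is klt. The bound on lengths of extremal rays shows that $K_Y+2nH_1$ and
\[
K_Y+(1+t)B+2nH_1\equiv-tK_Y+(1+t)f^*L+2nH_1
\]
are nef. Since $H_1-f^*L$ is ample, a bounded multiple of $H_1$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:mmp}
Let $g\colon W\to S$ be a contraction, with $W$ smooth and $S$ normal and quasi-projective. Let $\Gamma$ and $N\geq0$ be $\Q$-divisors such that:
\begin{enumerate}
\item[(i)] $K_W+\Gamma\sim_\Q0$ over $S$;
\item[(ii)] $\Gamma+N$ is effective and big over $S$, and $(W,\Gamma+N)$ is klt;
\item[(iii)] on the generic fiber, $N$ is exceptional over some normal projective model;
\item[(iv)] each prime divisor of $S$ is dominated by a prime divisor of $W$ that is not a component of $N$.
\end{enumerate}
Then there is a birational contraction $W\dto Y$ over $S$, with $Y$ $\Q$-factorial and projective over $S$, that contracts $N$. The pushforward $\Gamma_Y$ is effective and big over $S$, and $(Y,\Gamma_Y)$ has the same log discrepancies as $(W,\Gamma)$.
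\end{lemma}

\begin{proof}
By (iii) and (iv), $g_*\cO_W(mN)=\cO_S$ whenever $mN$ is integral. Since $K_W+\Gamma+N\sim_\Q N$ over $S$, the pair $(W,\Gamma+N)$ has a log terminal model $Y$ over $S$ on which $N_Y$ is relatively semiample \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}. The relative sections of sufficiently divisible multiples are unchanged, so $N_Y=0$. Both $K_W+\Gamma$ and $K_Y+\Gamma_Y$ are trivial over $S$. By the negativity lemma, their pullbacks to a common resolution agree.
\end{proof}

\begin{proposition}\label{prop:model}
For each $n\geq0$ and rational $\varepsilon\in(0,\frac12]$, there are $\eta,\varepsilon'\in(0,\frac12]$ and an integer $r\geq1$ with the following property.

Let $V$ be a smooth projective variety of dimension $n$. Let $B$ be a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1-\varepsilon]$, such that $K_V+B$ is pseudo-effective. Let $0<\lambda\leq\eta$. Suppose that $V$ is adapted to a finite connecting set $\cC$ of negative families, and that $(K_V+B)\cdot C<\lambda$ for all $C\in\cC$.

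Then there are a birational contraction $V\dto Y$ to a $\Q$-factorial projective variety, a $\Q$-divisor $B_Y$ that is at least the pushforward of $B$, and a very ample divisor $A$ on $Y$, such that $(Y,B_Y)$ is $\varepsilon'$-lc, $A^n\leq r$, and $r\lambda A\pm(K_Y+B_Y)$ is ample.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Finitely many upper bounds, depending only on $n$ and $\varepsilon$, will be imposed on $\eta$.

\smallskip\noindent\emph{Step 1: a fibration.}
Adding a small general ample divisor, we may assume that $B$ is big. Let $s\leq1$ be minimal such that $K_V+sB$ is pseudo-effective. For $C\in\cC$ we have $K_V\cdot C\leq-1$, so $B\cdot C\geq1$ and
\[
0\leq(K_V+sB)\cdot C<\lambda-(1-s).
\]
Thus $s>1-\lambda\geq\frac12$.

By \cite{BCHM}, $(V,sB)$ has a log terminal model $(V',sB')$ with a contraction $V'\to Z$ such that $K_{V'}+sB'$ is the pullback of an ample class $L$. Since $s$ is minimal, this class is not big on $V'$, so $\dim Z<n$. Restriction to a general fiber shows that $s$ is rational. Put
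\[
a_0(F)=a(F,V,sB),\qquad a(F)=a(F,V',sB').
\]
Then $a\geq a_0\geq\varepsilon$, and for $C\in\cC$,
\begin{equation}\label{eq:degree}
L\cdot C+\sum_{F\in\Div(V)}\big(a(F)-a_0(F)\big)F\cdot C=(K_V+sB)\cdot C<\lambda .
\end{equation}

\smallskip\noindent\emph{Step 2: the base.}
If $Z$ is a point, all the models and divisors in this step are trivial. For a divisor $D$ over $Z$, let $t(D)=\inf a(F)/m_F$, the infimum over all $F$ lying over $D$. Theorem~\ref{thm:birkar}(iii) gives $t(D)\geq\delta_0$. By the canonical bundle formula \cite[Theorem 0.2]{Amb}, there is a nef $\Q$-divisor $M$ on a smooth model of $Z$ such that
\begin{equation}\label{eq:cbf}
L\sim_\Q K_{Z_1}+\sum_{D\in\Div(Z_1)}(1-t(D))D+M
\end{equation}
on every smooth model $Z_1$ dominating it. We omit pullbacks from the notation.

Define
\[
c(D)=\min_F\frac{a(F)-a_0(F)}{m_F},\qquad b(D)=\min\{1-\delta_0/2,\ 1-t(D)+c(D)\}.
\]
The first minimum is over the $F\in\Div(V)$ lying over $D$, and is $\infty$ if there are none. Clearly $b(D)\geq1-t(D)$. If $F$ attains $c(D)$, then $1-t(D)+c(D)\geq1-a_0(F)/m_F\geq0$. So $b(D)\in[0,1-\delta_0/2]$. On any one model, $b(D)=0$ for all but finitely many $D$.

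Choose a smooth model $\widetilde Z$ on which \eqref{eq:cbf} holds, on which $b=\sum b(D)D$ has simple normal crossing support, and which is adapted to the images of the families in $\cC$ that are not contracted. These images are negative and connecting. For such a family, $D\cdot C=\sum m_F\,F\cdot C$, summed over the $F\in\Div(V)$ lying over $D$. Hence \eqref{eq:degree} and \eqref{eq:cbf} give
\[
(K_{\widetilde Z}+b+M)\cdot C\leq L\cdot C+\sum_{D\cdot C>0}c(D)\,D\cdot C<\lambda .
\]

Choose a small ample $\Q$-divisor $P$ on $\widetilde Z$ and a general effective $\Theta\sim_\Q M+P$ with small coefficients. Then $(\widetilde Z,b+\Theta)$ satisfies the hypotheses of the proposition, with the same $\lambda$ and with $\delta_0/2$ in place of $\varepsilon$. By induction we obtain a birational contraction $\widetilde Z\dto Z'$, an $\varepsilon_1$-lc pair $(Z',\Delta')$ with $\Delta'\geq b+\Theta$ on $Z'$, and a very ample $A'$ of degree at most $r_1$, such that $r_1\lambda A'\pm(K_{Z'}+\Delta')$ is ample. The constants $\varepsilon_1\leq\varepsilon$ and $r_1$ depend only on $n$ and $\varepsilon$.

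\smallskip\noindent\emph{Step 3: lifting the new boundary.}
Let $Z_1$ be a log resolution of $(Z',\Delta')$ that dominates $\widetilde Z$, and let $K_{Z_1}+\Delta_1$ be the pullback of $K_{Z'}+\Delta'$. Choose a general effective $P_1\sim_\Q P$ on $Z_1$ with small coefficients, and put $\Delta_2=\Delta_1+P_1-\Theta$. Write $t^+(D)=a(D,Z_1,\Delta_2)$. Then $t^+(D)\geq\varepsilon_1$ for all $D$, and
\begin{equation}\label{eq:tplus}
t^+(D)\leq1-b(D)\quad\text{for }D\in\Div(Z').
\end{equation}
Let $Q=\Delta_2-\sum(1-t(D))D$ on $Z_1$. Then $L+Q\sim_\Q K_{Z_1}+\Delta_1$. Since \eqref{eq:cbf} holds on all higher models, $\ord_DQ=t(D)-t^+(D)$ for every $D$.

Let $W$ be a smooth model dominating $V$ and $V'$ and mapping to $Z_1$. Define $\Gamma$ by letting $K_W+\Gamma$ be the sum of the pullbacks of $K_{V'}+sB'$ and $Q$. Then $K_W+\Gamma\sim_\Q g^*(K_{Z'}+\Delta')$, where $g\colon W\to Z'$. We choose $W$ so that $\Gamma$, the transform of $B$, the exceptional divisors over $V$, and $g^*\Delta'$ together have simple normal crossing support.

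Put $a^+(F)=a(F,W,\Gamma)$. For horizontal $F$ we have $a^+(F)=a(F)$. For $F$ lying over $D$,
\begin{equation}\label{eq:aplus}
a^+(F)=a(F)-m_F\,t(D)+m_F\,t^+(D).
\end{equation}
Hence $a^+\geq\varepsilon_1$, and $t^+(D)=\inf a^+(F)/m_F$.

Let $e(F)=a_0(F)$ for $F\in\Div(V)$, and let $e(F)=\varepsilon$ otherwise. Put
\[
N=\sum_{F\in\Div(W)}\max\{0,\,a^+(F)-e(F)\}\,F .
\]
We check the hypotheses of Lemma~\ref{lem:mmp} over $Z'$. Condition (i) is clear. The coefficient of $F$ in $\Gamma+N$ is $1-\min\{a^+(F),e(F)\}$. It lies in $[0,1)$ and is at least $1-e(F)$, so $\Gamma+N$ dominates a positive multiple of the pullback of $B$. This gives (ii). A horizontal $F\in\Div(V')$ has $a^+(F)=a_0(F)=e(F)$, which gives (iii).

For (iv), let $D\in\Div(Z')$. If $b(D)=1-t(D)+c(D)$, take $F$ attaining $c(D)$. By \eqref{eq:tplus} and \eqref{eq:aplus},
\[
a^+(F)\leq a(F)-m_F\,c(D)=e(F),
\]
as required. Otherwise $t^+(D)\leq\delta_0/2$. Suppose that every $F\in\Div(W)$ lying over $D$ is a component of $N$. Let $\mu>0$ be the minimum of $(a^+(F)-\varepsilon)/m_F$ over these $F$. Over a small enough neighborhood $S$ of the generic point of $D$, the divisor $\Gamma+\mu g^*D$ has coefficients at most $1-\varepsilon$, with equality on some component over $D$. If we redefine $N$ using this divisor, all four conditions of Lemma~\ref{lem:mmp} hold over $S$. The resulting pair is $\varepsilon$-lc, so Theorem~\ref{thm:birkar}(iii) gives $t^+(D)-\mu\geq\delta_0$. This contradiction proves (iv).

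\smallskip\noindent\emph{Step 4: the model.}
Let $(Y,\Gamma_Y)\to Z'$ be given by Lemma~\ref{lem:mmp}. If $\eta\leq1/r_1$, this is an $(n,r_1,\varepsilon_1)$-Fano type fibration. Lemma~\ref{lem:ample} provides a very ample $A$ with $A^n\leq r_2=r_2(n,\varepsilon)$, such that $A\pm K_Y$ and $r_1\lambda A\pm(K_Y+\Gamma_Y)$ are ample.

Since $N$ is contracted, $a^+(F)\leq e(F)\leq a_0(F)$ for all $F\in\Div(Y)$. Pulling $K_V+sB$ back to $W$ and pushing it forward shows that
\[
K_Y+\Gamma_Y-\sum_{F\in\Div(Y)}\big(a_0(F)-a^+(F)\big)F
\]
is pseudo-effective. Suppose that some $F\in\Div(Y)$ is exceptional over $V$. Then $a_0(F)\geq2\varepsilon$, because $B$ has simple normal crossings, while $a^+(F)\leq\varepsilon$. Intersecting with $A^{n-1}$ gives $\varepsilon\leq r_1r_2\lambda$, which is false for small $\eta$. So $V\dto Y$ is a birational contraction, and $\Gamma_Y$ is at least the pushforward of $sB$.

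Put $B_Y=\Gamma_Y/s$. Since $s^{-1}\leq1+2\lambda$, Theorem~\ref{thm:birkar}(ii) with $P=\Gamma_Y$ shows that $(Y,B_Y)$ is $\varepsilon_1/2$-lc for small $\eta$. Finally,
\[
K_Y+B_Y=s^{-1}(K_Y+\Gamma_Y)-(s^{-1}-1)K_Y,
\]
so $(2r_1+2)\lambda A\pm(K_Y+B_Y)$ is ample.
\end{proof}

For the rest of the section, $X$ is rationally connected of dimension $n\geq2$. Let $z$ be a polarization defined on a smooth model $W$. We say that $K+z$ is pseudo-effective if $K_W+z$ is; this does not depend on $W$. Let $\hat z$ be the smallest multiple of $z$ for which $K+\hat z$ is pseudo-effective. It is a positive multiple because $X$ is uniruled. Note that $\rho(\hat z,\hat z')\leq2\rho(z,z')$.

\begin{lemma}\label{lem:exists}
There is a constant $\kappa=\kappa(n)$ such that, for every rational ample class $z$ on a smooth model $W$, some negative family $C$ satisfies $(K+\hat z)\cdot C=0$ and $-K\cdot C\leq\kappa$.
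\end{lemma}

\begin{proof}
The minimal model program for $K_W$ with scaling of $z$ ends with a Mori fiber space $W'$, on whose fibers the pushforward of $K_W+\hat z$ is trivial \cite{BCHM}. In particular, $\hat z$ is rational. The general fiber $F$ is a terminal Fano variety. By \cite[Theorem 1.1]{Bir21}, $-mK_F$ is very ample of bounded degree for some $m=m(n)$.

Let $C$ be the family of curves cut out in general fibers by general members of $|-mK_F|$. Its general member misses any given subset of codimension two in $W'$, and so lies in the open set where $W'\dto W$ is an open immersion. Hence $W$ is adapted, $(K+\hat z)\cdot C=0$, and $-K\cdot C$ is bounded.

Let $f\colon X\dto Z$ be a fibration that does not contract $C$, and let $A$ be very ample on the smooth variety $Z$. Blow up $W$ so that $f$ is a morphism. For small rational $\theta>0$, the class $\hat z-\theta f^*A$ is represented by a simple normal crossing boundary $\Delta$. Adding $\theta$ times the pullback of a general member of $|A|$ gives a boundary that represents $\hat z$ and whose horizontal part is at most $\Delta$.

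By \cite[Theorem 3.4]{CP}, if $K_W$ plus a simple normal crossing boundary is pseudo-effective, then so is $K_{W/Z}$ plus the horizontal part of that boundary. Thus
\[
0\leq(K_{W/Z}+\Delta)\cdot C=-K_Z\cdot C-\theta A\cdot C,
\]
and $K_Z\cdot C<0$.
\end{proof}

\begin{proposition}\label{prop:divisors}
There are $\eta_0\in(0,1]$ and $N_0$, depending only on $n$, with the following property. Let $z$ be a polarization with $K+z$ pseudo-effective. Let $\cC$ be a set of negative families satisfying $(K+z)\cdot C<\eta_0$ and $-K\cdot C\leq\kappa$, and let $\cC_0\subset\cC$ be connecting. Then $I(\cC)\setminus I(\cC_0)$ has at most $N_0$ elements, and $I(\cC)=\Div(Y')$ for a $\Q$-factorial model $Y'$.
\end{proposition}

\begin{proof}
Let $\eta,\varepsilon',r$ be the constants of Proposition~\ref{prop:model} for $\varepsilon=\frac12$. Put $\lambda=2\eta_0$. We require $\lambda\leq\eta$ and $r^2\lambda<\frac12$, and impose one more bound below.

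The functions that are constant along a set of families form a relatively algebraically closed subfield of $\C(X)$. Chains of such subfields are finite, so we may assume that $\cC_0$ is finite.

Let $W$ be a smooth model, adapted to $\cC_0$, on which $z$ is defined. Put $J=\Div(W)\setminus I(\cC_0)$. A function whose divisor is supported on $J$ is constant along $\cC_0$, and hence constant. So $J$ is linearly independent in the finitely generated group $\operatorname{Pic}(W)$, and $J$ is finite. After blowing up, we may assume that $J$ has simple normal crossings.

Since $z\cdot C\leq\kappa+1$ on $\cC$, we can approximate $z$ by a rational ample class $z'$ such that $K_W+z'$ is big and $(K+z')\cdot C<\lambda$ for all $C\in\cC$. Represent $z'$ by a general boundary $B_0$ with small coefficients. Apply Proposition~\ref{prop:model} to $\cC_0$ and $B=B_0+\frac12\sum_{E\in J}E$, obtaining $Y$, $B_Y$ and $A$.

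Let $B_0'$ be the pushforward of $B_0$. Then $K_Y+B_0'$ is pseudo-effective, whereas $(K_Y+B_Y)\cdot A^{n-1}\leq r^2\lambda<\frac12$. So no member of $J$ lies on $Y$. That is,
\begin{equation}\label{eq:lower}
\Div(Y)\subset I(\cC_0).
\end{equation}

Next, let $E$ be exceptional over $Y$ with $E\cdot C>0$ for some $C\in\cC$. Choose an effective $\Delta\sim_\Q K_W+B_0$, and a model $W'$ adapted to $C$ with morphisms $p\colon W'\to W$ and $q\colon W'\to Y$. The effective divisor $\Delta'=p^*\Delta+K_{W'/W}$ represents $K_{W'}+z'$, so $\ord_E\Delta'\leq\Delta'\cdot C<\lambda$. On the other hand,
\[
p^*\Delta-q^*\Delta_Y=\sum_F\big(a(F,Y,B_0')-a(F,W,B_0)\big)F,
\]
since both sides are $q$-exceptional and they are $\Q$-linearly equivalent. Therefore
\[
\ord_E\Delta'\geq a(E,Y,B_0')-a(E,W,B_0)+a(E,W,0)-1\geq a(E,Y,B_Y)-1 .
\]
We conclude that $a(E,Y,B_Y)<1+\lambda$.

Choose $D\in|rA|$ containing the singular locus of $Y$. Such a divisor is obtained by projecting $Y$ finitely and birationally onto a hypersurface and taking a partial derivative of its equation. Put $P=B_Y+D$. If the center of $E$ lies in the singular locus, then $\ord_ED\geq1$. Otherwise $a(E,Y,0)\geq2$, so $\ord_EB_Y>1-\lambda$. In both cases $\ord_EP\geq\frac12$.

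Apply Theorem~\ref{thm:birkar}(ii) to the identity of $Y$, with the very ample divisor $rA$. Halving the resulting constant, we get a rational $t=t(n)\in(0,1]$ such that $(Y,B_Y+tP)$ is $\varepsilon'/2$-lc. We require $\lambda\leq t/2$. Then $E$ belongs to the finite set $\cE$ of exceptional divisors with log discrepancy at most $1$ for this pair. Thus
\begin{equation}\label{eq:upper}
I(\cC)\subset\Div(Y)\cup\cE .
\end{equation}

By \cite[Corollary 1.4.3]{BCHM}, each subset of $\cE$ is the set of exceptional divisors of a $\Q$-factorial model over $Y$. Together with \eqref{eq:lower} and \eqref{eq:upper}, this produces $Y'$.

It remains to bound the size of $\cE$. The model extracting all of $\cE$, with its crepant boundary, is a Fano type fibration over $Y$. Its constants depend only on $n$, because $K_Y+2nA$ is nef and
\[
K_Y+B_Y+tP\sim_\Q(1+t)(K_Y+B_Y)-tK_Y+trA .
\]
By Theorem~\ref{thm:birkar}(i), its Picard number is at most some $N_0=N_0(n)$. Hence $\cE$ has at most $N_0$ elements.
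\end{proof}

\section{Decomposition of a Slab Over Stabilizers}\label{sec:main}

We now combine Sections~\ref{sec:slabs} and~\ref{sec:models}. Theorem~\ref{thm:margulis} turns slowly varying polarizations into a decomposition over cosets of stabilizers, and Lemma~\ref{lem:stabilizers} treats those stabilizers.

\begin{definition}
Let $X$ be a complex projective variety of dimension $n$. A \emph{structure} on $X$ is one of the following:
\begin{enumerate}
\item a relatively algebraically closed subfield $L\subset\C(X)$ containing $\C$, whose transcendence degree is strictly between $0$ and $n$;
\item a set of the form $\Div(Y)$, where $Y$ is a $\Q$-factorial model of $X$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:margulis}
For each $n\geq2$ there are an integer $m$ and a $\delta>0$ with the following property. If $X$ is rationally connected of dimension $n$, then there are $\Bir(X)$-equivariant maps $O_1,\dots,O_m$ from $\Pol(X)$ to the set of structures on $X$, such that on each closed $\delta$-ball at least one $O_i$ is constant.
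\end{theorem}

\begin{proof}
For $z\in\Pol(X)$ and $\lambda>0$, let $\cC(z,\lambda)$ be the set of negative families with $(K+\hat z)\cdot C<\lambda$ and $-K\cdot C\leq\kappa$. If $\lambda\leq1$, these satisfy $\hat z\cdot C\leq\kappa+1$. Hence
\begin{equation}\label{eq:interleave}
\cC(z,\lambda)\subset\cC\big(z',\,\lambda+(\kappa+1)(e^{2\rho(z,z')}-1)\big).
\end{equation}
Every polarization is a $\rho$-limit of rational ample classes on a smooth model. So $\cC(z,\lambda)$ is non-empty, by Lemma~\ref{lem:exists} and \eqref{eq:interleave}.

Let $0<\lambda\leq\eta_0$. If $\cC(z,\lambda)$ is not connecting, let $O(z,\lambda)$ be the field of functions that are constant along it. This is a structure of the first kind. If it is connecting, let $O(z,\lambda)=I(\cC(z,\lambda))$. By Proposition~\ref{prop:divisors}, this is a structure of the second kind. The construction is equivariant.

As $\lambda$ increases, $O(z,\lambda)$ runs first through a decreasing chain of at most $n-1$ fields, and then through an increasing chain of sets of divisors. Proposition~\ref{prop:divisors} shows that the second chain has at most $N_0+1$ terms. So $O(z,\cdot)$ takes at most $m=n+N_0$ values, each on an interval.

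Put $\beta=\eta_0/3m$, $\lambda_i=(3i-1)\beta$ and $O_i(z)=O(z,\lambda_i)$ for $1\leq i\leq m$. Choose $\delta$ with $(\kappa+1)(e^{2\delta}-1)\leq\beta$. Given $z$, the function $O(z,\cdot)$ is constant on one of the $m$ disjoint intervals $[\lambda_i-\beta,\lambda_i+\beta]$. If $\rho(z,z')\leq\delta$, then \eqref{eq:interleave} gives
\[
\cC(z,\lambda_i-\beta)\subset\cC(z',\lambda_i)\subset\cC(z,\lambda_i+\beta).
\]
It follows that $O_i(z')=O_i(z)$.
\end{proof}

\begin{lemma}\label{lem:stabilizers}
Assume that all countable groups of birational transformations of complex varieties of dimension less than $n$ belong to $\wD$. If $\dim X=n$ and a countable subgroup $G\subset\Bir(X)$ fixes a structure, then $G$ belongs to $\wD$.
\end{lemma}

\begin{proof}
Suppose that $G$ preserves a field $L$. Its image in $\Aut(L/\C)$ is in $\wD$ by assumption. The kernel acts faithfully on $\C(X)\otimes_L\overline L$, which is the function field of a variety of dimension less than $n$ over $\overline L\cong\C$. So the kernel is in $\wD$ as well, and (D2) applies.

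Suppose that $G$ preserves $\Div(Y)$. Then it acts on $Y$ by isomorphisms in codimension one. Since $Y$ is $\Q$-factorial, $G$ acts linearly on the finite dimensional space $N^1(Y)$. An element of the kernel takes an ample divisor to a numerically equivalent one, and so is an automorphism of $Y$. The automorphisms fixing an ample class form an algebraic group with finitely many components. The identity component is linear modulo its center, by the adjoint representation. Again (D2) applies.
\end{proof}

\begin{theorem}\label{thm:wFDC}
Every birational group has weak finite decomposition complexity.
\end{theorem}

\begin{proof}
Let $G\subset\Bir(X)$ be countable. Then $X$ and the elements of $G$ are defined over a countable field, which embeds in $\C$. So we may assume that $X$ is a smooth complex projective variety. We use induction on $n=\dim X$. The case $n=0$ is trivial, and if $n=1$ then $G$ fixes $\Div(X)$.

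If $X$ is not uniruled, it has a $\Q$-factorial model on which every birational transformation is an isomorphism in codimension one \cite[\S4]{PS}. If $X$ is uniruled but not rationally connected, then $G$ preserves the function field of the base of the maximal rationally connected fibration \cite[IV.5]{Kol}. In these cases Lemma~\ref{lem:stabilizers} applies.

Now let $X$ be rationally connected, with $n\geq2$. By Lemma~\ref{lem:slabs}, it suffices to show that each family $\cS_c$ is $(m-1)$-decomposable over $\wD$, where $m$ and $\delta$ are as in Theorem~\ref{thm:margulis}. Given $R$, let $P$ and $z_x$ be provided by Proposition~\ref{prop:slow}. For a $c$-slab $\Sigma$, an index $i$ and a structure $O$, put
\[
\Sigma_{i,O}=\{x\in\Sigma\mid O_i(z)=O\text{ whenever }\rho(z,z_x)\leq\delta\}.
\]
These sets cover $\Sigma$. If $x\in\Sigma_{i,O}$, $y\in\Sigma_{i,O'}$ and $d(x,y)\leq R$, then $O=O_i(z_y)=O'$. So for fixed $i$ they are $R$-disjoint.

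We finish by covering each piece with cosets, as in \cite[\S3]{NR}. If $x\in\Sigma_{i,O}$, then $z_x=xz$ for some $z\in P$, and $x\,O_i(z)=O$. For fixed $z$, the solutions $x$ of this equation lie in one left coset of the stabilizer of $O_i(z)$ in $G$. There are finitely many of these stabilizers, independently of $\Sigma$ and $O$, and each is in $\wD$ by Lemma~\ref{lem:stabilizers}. Thus every $\Sigma_{i,O}$ is covered by at most $\#P$ isometric copies of groups from a fixed finite list in $\wD$. By (D1), the family of all $\Sigma_{i,O}$ belongs to $\wD$.
\end{proof}

Theorems~\ref{thm:wFDC} and~\ref{thm:cd} together give our main result.

\begin{theorem}\label{thm:asdim}
If $G$ is a birational group of finite virtual cohomological dimension, then $\asdim(G)\leq\vcd(G)+1$. \qed
\end{theorem}

\section{Aspherical Manifolds and Automorphism Groups}

A closed aspherical manifold $M$ satisfies the \emph{Stable Borel Conjecture} if, for every closed manifold $M'$ homotopy equivalent to $M$, the products $M\times\R^k$ and $M'\times\R^k$ are homeomorphic for some $k$. This holds when $\pi_1(M)$ has finite decomposition complexity \cite{GTY12}, and in particular when it has finite asymptotic dimension \cite[Theorem 4.1]{GTY13}. For a group with finite asymptotic dimension and a finite classifying space, the assembly map in algebraic $K$-theory is split injective for every coefficient ring \cite{Bar}. In both settings the cohomological dimension is finite, so Theorem~\ref{thm:asdim} applies.

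\begin{corollary}\label{cor:borel}
A closed aspherical manifold whose fundamental group is birational satisfies the Stable Borel Conjecture. If a birational group $G$ has a finite classifying space, then the assembly map $H_*(BG;\mathbf{K}R)\to K_*(RG)$ is split injective for every ring $R$. \qed
\end{corollary}

Automorphism groups provide non-linear examples. The group $\Aut(F_k)$ acts faithfully on $\operatorname{Hom}(F_k,SL_2(\C))$, because the free group $F_k$ embeds in $SL_2(\C)$. For $k\geq3$, $\Out(F_k)$ acts faithfully on the corresponding character variety \cite{Hor}. Their virtual cohomological dimensions are $2k-2$ and $2k-3$ \cite{CV}. We obtain the following strengthening of the exactness theorem of Bestvina, Guirardel and Horbez \cite{BGH}.

\begin{corollary}
For $k\geq3$, $\asdim(\Aut(F_k))\leq2k-1$ and $\asdim(\Out(F_k))\leq2k-2$. \qed
\end{corollary}

Finite decomposition complexity is defined like its weak version, but allows only $1$-decompositions. By Theorem~\ref{thm:asdim}, it holds for birational groups of finite virtual cohomological dimension. Our decomposition of a slab uses more than two colors, which leaves the following open.

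\begin{question}
Does every birational group have finite decomposition complexity?
\end{question}

Section~\ref{sec:models} depends on the minimal model program and on boundedness theorems in characteristic zero.

\begin{question}
Do Theorems~\ref{thm:wFDC} and~\ref{thm:asdim} hold in positive characteristic?
\end{question}

\end{document}
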